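# A positive characterization of rational maps without hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a finite computation on a graph certify that a branched self-cover of the sphere is equivalent to a rational map? Dylan Thurston found such a certificate for maps in which every post-critical cycle contains a branch point. We give one with no hypothesis on the post-critical cycles. A post-critically finite branched self-cover is equivalent to a non-Lattès rational map if and only if there is a metric graph on which long taut paths lose energy when they are lifted. This includes maps whose Julia set is the whole sphere, and the map never needs to be iterated.

## 1. Introduction

We remove the hyperbolicity hypothesis from the positive characterization of rational maps in [T20].

**Definition 1.1.** A *branched self-cover* $f\colon (S^2,P)\to(S^2,P)$ is an orientation-preserving branched covering of degree $d\ge2$, with a finite forward-invariant set $P$ containing the critical values. *Equivalence* means conjugacy up to isotopy relative to $P$.

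Let $P_F$ be the set of points of $P$ whose orbit contains a periodic critical point, and let $P_J=P\setminus P_F$. The map is of *hyperbolic type* if $P_J=\emptyset$, of *non-compact type* if $P_F\ne\emptyset$, and of *compact type* if $P_F=\emptyset$.

An *elastic graph* is a finite graph with a length $\alpha(e)>0$ on each edge. If an elastic graph $G$ is a spine of $S^2\setminus P$, then $G_n=f^{-n}(G)$ inherits lengths from $G$, and retraction gives a map $\phi_G^n\colon G_n\to G$. The *embedding energy* of a piecewise-linear (PL) map $\psi$ is

$$\operatorname{Emb}(\psi)=\operatorname*{ess\,sup}_y\sum_{x\in\psi^{-1}(y)}|\psi'(x)|, \tag{1.1}$$

and $\operatorname{Emb}[\psi]$ is its infimum over the homotopy class. By [T20, Theorem 1], a map of hyperbolic type is equivalent to a rational map exactly when $\operatorname{Emb}[\phi^n_G]<1$ for some $G$ and $n$.

Two limitations are discussed in [T20, §1.2]. For some maps no spine works with $n=1$. More seriously, a criterion based on graphs is considered unlikely for maps of compact type. For these the Julia set is the sphere, which is not an inverse limit of graphs.

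**Question 1.2.** Is there a positive criterion, in terms of finite graphs, that covers maps of all three types?

We answer this by measuring an energy along paths of a definite length, after pulling them tight in an orbifold.

Let $\nu_f(x)$ be the least common multiple of the local degrees $\deg_y f^n$ over all $n$ and $y$ with $f^n(y)=x$. This defines the orbifold $\mathcal O_f$, which has $\chi(\mathcal O_f)\le0$ [DH93]. We say $f$ is of *Lattès type* if $\nu_f$ is finite and $\chi(\mathcal O_f)=0$. A rational map of Lattès type is a *Lattès map*.

Fix a function $\nu$ on $S^2$ that is $1$ off $P$, an integer at least $2$ on $P_J$, and $\infty$ on $P_F$, such that

$$\nu(x)\deg_x f\ \text{ divides }\ \nu(f(x))\quad\text{for all }x.$$

For instance, take $\nu=2\nu_f$ on $P_J$. Let $\mathcal O$ be the orbifold $(S^2,\nu)$. Its fundamental group $\Pi$ is the quotient of $\pi_1(S^2\setminus P)$ by the $\nu(p)$-th power of a loop around each $p\in P_J$. For maps of hyperbolic type, $\mathcal O=S^2\setminus P$.

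**Definition 1.3.** An *elastic net* is a connected elastic graph $G$ embedded in $S^2\setminus P$ and containing a spine. Let $\phi_G^n\colon G_n\to G$ be any map homotopic in $S^2\setminus P$ to the inclusion.

For a path $c$ in $G$, let $|c|$ be the least length of a path in $G$ that is homotopic to $c$ in $\mathcal O$ with endpoints fixed. Call $c$ *taut* if its length is $|c|$. For $L>0$, put

$$\operatorname{PE}_L(\phi^n_G)=\max_c\ \frac1{|c|^2}\sum_{c'}|\phi_G^n\circ c'|^2. \tag{1.2}$$

The maximum is over taut edge-paths $c$ with $L\le|c|<L+\max_e\alpha(e)$, and the sum is over the $d^n$ lifts $c'$ of $c$ by $f^n$. The *path energy* is

$$\operatorname{PE}[\phi^n_G]=\inf_{L>0}\operatorname{PE}_L(\phi_G^n).$$

By Lemma 2.3, the path energy does not depend on the choice of $\phi_G^n$, and it equals the limit of (1.2) as $L\to\infty$.

**Theorem 1.** *For any branched self-cover $f\colon(S^2,P)\to(S^2,P)$, the following are equivalent.*

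1. *$f$ is equivalent to a rational map that is not a Lattès map.*
2. *Some elastic net $G$ has $\operatorname{PE}[\phi^1_G]<1$.*
3. *Some elastic net $G$ has $\operatorname{PE}[\phi^n_G]<1$ for some $n\ge1$.*
4. *Every elastic net $G$, and in particular every elastic spine, has $\operatorname{PE}[\phi^n_G]<1$ for all large $n$.*

A certificate of rationality is thus a single inequality $\operatorname{PE}_L(\phi^n_G)<1$. It involves finitely many paths, and taut lengths can be computed because $\Pi$ has solvable word problem. The maps left out, those of Lattès type, are classified in [DH93, §9].

When there is a periodic critical point, the method also gives the criterion of [T20] with the embedding energy itself. Spines must then be replaced by *orbi-spines*, which pass through $P_J$ (Definition 7.1).

**Theorem 2.** *For a branched self-cover $f$ of non-compact type, the following are equivalent.*

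1. *$f$ is equivalent to a rational map.*
2. *Some elastic orbi-spine $G$ has $\operatorname{Emb}[\phi^n_G]<1$ for some $n\ge1$.*
3. *Every elastic orbi-spine $G$ has $\operatorname{Emb}[\phi^n_G]<1$ for all large $n$.*

For self-covers of the sphere of hyperbolic type, Theorem 2 is exactly [T20, Theorem 1].

The proof of Theorem 1 has four ingredients. The first is a description of path energy in the universal cover of $\mathcal O$, which lets us replace graphs by conformal metrics (Section 2).

The second is that path energy bounds the eigenvalues in W. Thurston's obstruction theorem (Section 3).

The third is Minkowski's inequality. If pushing forward by $f$ does not increase the area form of a conformal metric, then lifting does not increase the energy of paths. In non-compact type area escapes to the attracting cycles, so the inequality can be made strict (Section 4).

The fourth and main ingredient is strictness in compact type, where no area escapes (Section 5). We use the metric whose area form is the absolutely continuous invariant measure. A geodesic that loses no energy must be stretched at a constant rate by each inverse branch. Unless $f$ is a Lattès map, some branch has stretch zero at some point, so all such geodesics avoid an open set. A small change of metric then makes every geodesic of unit length lose energy.

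### 1.1. Prior work

The growth rate of $\operatorname{PE}[\phi_G^n]$ is the square of the $\ell^2$-*contraction coefficient* of the self-similar group $\Pi$. The $\ell^p$-contraction coefficients $\eta_p$ are studied by Matte Bon, Nekrashevych and Zheng [MNZ, §4]. They show that $\eta_p<1$ when $p$ exceeds the Ahlfors-regular conformal dimension of the limit space. They also relate $\eta_p$ to W. Thurston's linear transformation, and Lemma 3.2 below is a version of that relation.

Pilgrim and D. Thurston [PT] related graph energies to conformal dimension, and Nekrashevych [N26a, N26b] extended this to sub-hyperbolic systems. These results give contraction at $p=2$ when the conformal dimension is less than $2$, which is the non-compact case. Theorem 2 is close to what can be assembled from them, and an orbigraph theorem of this kind was announced without proof in [T20, §1.2]. We include a short direct proof.

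The new content of Theorem 1 is the compact case, together with condition (2). In compact type the conformal dimension is exactly $2$, so the results above give no strict inequality at $p=2$. Indeed, Corollary 8.1 shows that their bounds fail to be sharp for every non-Lattès map of this type.

There are other characterizations in compact type. Expanding maps are recognized as rational by the quasisymmetry class of a visual metric [BM17, Chapter 18], which is not a finite condition. Rationality is decidable [BBY12], by an algorithm that uses candidate rational maps. Contraction for $p=\infty$ characterizes expansion [HP12, BD18], and Theorem 1 is the counterpart for $p=2$.

The invariant measure in Section 5 is classical [BM17, Chapter 19]. Using it to single out Lattès maps is in the spirit of Zdunik's theorem [Z90]. Finally, unlike the proof in [T20], ours relies on W. Thurston's theorem.

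### 1.2. Future directions

Section 5 uses compactness, so it gives no bound on $L$ or on the size of the net in condition (2). Effective bounds would be useful. That net is usually not a spine, and we do not address the conjecture in [T20] that crochet maps have a spine with $\operatorname{Emb}[\phi^1_G]<1$.

## 2. Path energy in the universal cover

Since $\nu_f$ divides $\nu$, we have $\chi(\mathcal O)\le\chi(\mathcal O_f)\le0$. So $\Pi$ is infinite, and the universal cover $\varpi\colon U\to S^2\setminus P_F$ of $\mathcal O$ is a plane. The map $\varpi$ has local degree $\nu(x)$ over $x$ and deck group $\Pi$. We write $\widetilde X=\varpi^{-1}(X)$.

The weights $\nu'(y)=\nu(f(y))/\deg_yf$ define an orbifold that covers $\mathcal O$ by $f$ with degree $d$. Hence $\varpi$ has exactly $d$ lifts through $f$. Since $\nu$ divides $\nu'$, each of these lifts further through $\varpi$. This gives *inverse branches*

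$$g_1,\dots,g_d\colon U\to U,\qquad f\circ\varpi\circ g_i=\varpi .$$

For a word $v=i_1\cdots i_n$, put $g_v=g_{i_1}\circ\dots\circ g_{i_n}$. The maps $\varpi\circ g_v$ are the $d^n$ lifts of $\varpi$ through $f^n$, and precomposition by $h\in\Pi$ permutes them. So there are a unique word $v\cdot h$ and a unique $h_v\in\Pi$ with

$$g_v\circ h=h_v\circ g_{v\cdot h}. \tag{2.1}$$

This is the wreath recursion of $f$ [N05]. An isotopy of $f$ relative to $P$ composes the $g_i$ with a homeomorphism commuting with $\Pi$, so it does not change the recursion.

**Definition 2.1.** A *model* is a proper geodesic metric space $Y$ with a proper, cocompact, isometric action of $\Pi$. Choose $o\in Y$, put $\|h\|_Y=\operatorname{dist}(o,ho)$, and set

$$E_n(Y)=\limsup_{h\to\infty}\ \frac1{\|h\|_Y^2}\sum_{|v|=n}\|h_v\|_Y^2 .$$

Bounded errors in the lengths do not affect $E_n(Y)$, so it does not depend on $o$ or on the choice of the $g_i$. If $\|h\|_{Y'}\le A\|h\|_Y+C$ and $\|h\|_Y\le A'\|h\|_{Y'}+C$ for all $h$, then

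$$E_n(Y')\le(AA')^2E_n(Y)\quad\text{for all }n. \tag{2.2}$$

By the Švarc–Milnor lemma, such constants exist for any two models.

**Lemma 2.2.** *Let $Y$ be a model, and let $b_v\colon Y\to Y$, for $|v|=n$, be continuous maps with $b_v\circ h=h_v\circ b_{v\cdot h}$. Then*

$$\Delta(x,y)=\Bigl(\sum_{|v|=n}\operatorname{dist}(b_vx,b_vy)^2\Bigr)^{1/2}$$

*is a continuous $\Pi$-invariant pseudo-metric, and*

$$E_n(Y)=\limsup_{\operatorname{dist}(x,y)\to\infty}\frac{\Delta(x,y)^2}{\operatorname{dist}(x,y)^2}.$$

*Proof.* The function $\Delta$ is pulled back from the $\ell^2$ product metric on $Y^{d^n}$. It is invariant because $v\mapsto v\cdot h$ is a permutation. By cocompactness, $\Delta$ is bounded on pairs at bounded distance, so the upper limit can be computed on pairs $(o,ho)$. For these,

$$\operatorname{dist}(b_vo,b_vho)=\operatorname{dist}(b_vo,h_vb_{v\cdot h}o)=\|h_v\|_Y+O(1).\qquad\square$$

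If $G$ is an elastic net, then $\pi_1(G)\to\Pi$ is onto. So $\widetilde G$ is connected, and it is a model.

**Lemma 2.3.** *For an elastic net, $\operatorname{PE}[\phi^n_G]=\lim_{L\to\infty}\operatorname{PE}_L(\phi^n_G)=E_n(\widetilde G)$.*

*Proof.* Lifting the homotopy from the inclusion to $\phi_G^n$ gives an equivariant map $\widetilde\phi\colon\widetilde G_n\to\widetilde G$. Apply Lemma 2.2 to $b_v=\widetilde\phi\circ g_v$.

Taut paths are the projections of geodesics in $\widetilde G$. If $c$ lifts to a geodesic from $x$ to $y$, the sum in (1.2) is $\Delta(x,y)^2$. Hence $\limsup_L\operatorname{PE}_L\le E_n(\widetilde G)$.

Conversely, fix $L$. Any geodesic edge-path can be cut into pieces of the lengths allowed in (1.2) and one piece shorter than $L$. The triangle inequality gives $\Delta\le\sqrt{\operatorname{PE}_L}\cdot\operatorname{dist}+C_L$. So $E_n(\widetilde G)\le\operatorname{PE}_L$ for every $L$. $\square$

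## 3. Obstructions

A *multi-curve* is a family of disjoint, pairwise non-homotopic simple closed curves $\gamma_i$ in $S^2\setminus P$, each with at least two points of $P$ on either side. Its *Thurston matrix* has entries $M_{ij}=\sum 1/\deg\delta$. The sum is over the components $\delta$ of $f^{-1}(\gamma_i)$ homotopic to $\gamma_j$, and $\deg\delta$ is the degree of $\delta\to\gamma_i$. We use the marked form of W. Thurston's theorem.

**Theorem 3.1** ([DH93], [BCT14, §2]). *Suppose that $\mathcal O_f$ does not have signature $(2,2,2,2)$, and that the Thurston matrix of every multi-curve has spectral radius less than $1$. Then $f\colon(S^2,P)\to(S^2,P)$ is equivalent to a rational map.*

If a closed curve $\gamma$ in $S^2\setminus P$ represents $h\in\Pi$, its *stable length* in a model $Y$ is

$$\ell_Y(\gamma)=\lim_k\|h^k\|_Y/k=\inf_k\|h^k\|_Y/k.$$

The curve need not be simple. Its pull-back by $f^n$ is a union of closed curves, its *closed lifts*, whose degrees add up to $d^n$.

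**Lemma 3.2** (compare [MNZ, §4]). *The closed lifts $\delta$ of $\gamma$ by $f^n$ satisfy*

$$\sum_\delta\frac{\ell_Y(\delta)^2}{\deg\delta}\le E_n(Y)\,\ell_Y(\gamma)^2 .$$

*Proof.* Closed lifts of degree $m$ correspond to cycles of length $m$ of the permutation $v\mapsto v\cdot h$. If $v$ lies in the cycle of $\delta$, then $(h^m)_v$ represents $\delta$, and $(h^k)_v=((h^m)_v)^{k/m}$ whenever $m$ divides $k$. So for $k$ divisible by all the cycle lengths,

$$\sum_{|v|=n}\|(h^k)_v\|_Y^2\ \ge\ k^2\sum_\delta\frac{\ell_Y(\delta)^2}{\deg\delta}.$$

If $h$ has infinite order, divide by $k^2$ and let $k\to\infty$. If $h$ has finite order, the same inequality shows that every $\ell_Y(\delta)$ is zero. $\square$

**Proposition 3.3.** *If $E_n(Y)<1$ for some model $Y$ and some $n\ge1$, then $f$ is equivalent to a rational map that is not a Lattès map.*

*Proof.* Write $E=E_n(Y)$. Degrees multiply under composition, so the inequality of Lemma 3.2 holds for $f^{jn}$ with constant $E^j$.

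Suppose first that $f$ is of Lattès type. Relative to its post-critical set, $f$ is equivalent to the quotient of an affine map $x\mapsto Ax+b$ of $\mathbb R^2$ by the crystallographic group $\pi_1(\mathcal O_f)$. Here $\det A=d$, and $A$ normalizes the finite group of rotational parts ([DH93, §9], [BM17, Chapter 3]). The group $\Pi$ acts on $\mathbb R^2$ through its quotient $\pi_1(\mathcal O_f)$, so Euclidean translation length is at most $C\ell_Y$ for some constant $C$.

Let $\gamma$ represent the translation by a lattice vector $t$. A closed lift $\delta$ of $\gamma$ by $f^{jn}$ has translation length $\deg\delta\cdot|A^{-jn}t|$. Therefore

$$d^{jn}|A^{-jn}t|^2\le C^2E^j\ell_Y(\gamma)^2\longrightarrow0 .$$

Applying this to a basis of the lattice gives $d^{jn/2}A^{-jn}\to0$. These matrices have determinant $1$, a contradiction. So $f$ is not of Lattès type, and in particular its signature is not $(2,2,2,2)$.

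Now let $\{\gamma_i\}$ be a multi-curve with Thurston matrix $M$. Each side of $\gamma_i$ has as its orbifold group a free product of at least two non-trivial cyclic groups, in which $\gamma_i$ has infinite order. The group $\Pi$ is the amalgam of the two sides, so $\gamma_i$ has infinite order in $\Pi$. Since $\Pi$ is word-hyperbolic or virtually abelian, its cyclic subgroups are undistorted. Thus $x_i=\ell_Y(\gamma_i)^2>0$.

The entry $(M^n)_{ij}$ is at most the sum of $1/\deg\delta$ over the components $\delta$ of $f^{-n}(\gamma_i)$ homotopic to $\gamma_j$. Lemma 3.2 therefore gives $M^nx\le Ex$ in each coordinate. As $x$ is positive, $M$ has spectral radius at most $E^{1/n}<1$, and Theorem 3.1 applies. $\square$

## 4. Pushing forward conformal metrics

In this section and the next, $f$ is rational. We identify $U$ with $\mathbb D$ or $\mathbb C$, so that $\varpi$ and the $g_i$ are holomorphic. Let $\sigma$ be the metric $|dz|/(1-|z|^2)$ or $|dz|$, respectively.

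A *core* is a compact set $K$ with $f^{-1}(K)\subset K$, obtained from $\widehat{\mathbb C}$ by removing a small smooth open disk around each point of $P_F$. The disks are required to lie in the Fatou set and to have disjoint closures. Since the cycles in $P_F$ are attracting, cores exist with the disks as small as we like. In compact type, $K=\widehat{\mathbb C}$. In all cases $\widetilde K$ is connected and $g_i(\widetilde K)\subset\widetilde K$.

By a *metric* we mean a continuous $\Pi$-invariant conformal metric $\tau$ on $U$ with at most isolated zeros. Let $\operatorname{dist}_\tau$ be the infimum of the $\tau$-lengths of piecewise-smooth paths in $\widetilde K$. This distance induces the usual topology, and it is complete by cocompactness. By the Hopf–Rinow theorem, $(\widetilde K,\operatorname{dist}_\tau)$ is a model. Put

$$f_*\tau^2=\sum_{i=1}^dg_i^*\tau^2,\qquad \Delta_\tau(x,y)=\Bigl(\sum_{i=1}^d\operatorname{dist}_\tau(g_ix,g_iy)^2\Bigr)^{1/2}.$$

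On the sphere, $f_*$ is the usual push-forward of area forms. For a piecewise-smooth path $c$, Minkowski's integral inequality gives

$$\Bigl(\sum_i\operatorname{length}_\tau(g_i\circ c)^2\Bigr)^{1/2}\le\int_c\sqrt{f_*\tau^2}. \tag{4.1}$$

**Lemma 4.1.** *If $f_*\tau^2\le\kappa^2\tau^2$ on a neighborhood in $\widetilde K$ of a geodesic from $x$ to $y$, then $\Delta_\tau(x,y)\le\kappa\operatorname{dist}_\tau(x,y)$.*

*Proof.* Cut the geodesic into short pieces, and replace each by a nearly shortest piecewise-smooth path. The result stays in the neighborhood and has length arbitrarily close to $\operatorname{dist}_\tau(x,y)$. Apply (4.1). $\square$

Let $\sigma_n^2=f_*^n\sigma^2=\sum_{|v|=n}g_v^*\sigma^2$. For holomorphic $g$, the density of $g^*\sigma^2$ is $\sum_{j\ge0}(j+1)|g(z)^jg'(z)|^2$ on $\mathbb D$, and $|g'(z)|^2$ on $\mathbb C$. So the density $w_n$ of $\sigma_n^2$ is a sum of squared moduli of holomorphic functions. In particular it is subharmonic.

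Let $K'$ be a core, and let $Q$ be a compact subset of the interior of $\widetilde{K'}$. The sub-mean value inequality gives

$$\sup_Qw_n\le C\operatorname{Area}_{\sigma_n}(K')=C\operatorname{Area}_\sigma(f^{-n}(K')), \tag{4.2}$$

with $C$ independent of $n$.

**Proposition 4.2.** *Let $f$ be rational of non-compact type, and let $K$ be a core. There are a metric $\tau\ge\sigma$ and a number $\theta<1$ with $f_*\tau^2\le\theta^2\tau^2$ on $\widetilde K$. Consequently $\Delta_\tau\le\theta\operatorname{dist}_\tau$.*

*Proof.* Take a core $K'$ containing $K$ in its interior. Every orbit in the Fatou set converges to a cycle in $P_F$, so the sets $f^{-n}(K')$ decrease to the Julia set $J$.

The set $J$ has zero area. Indeed, since $J\ne\widehat{\mathbb C}$, almost every orbit in $J$ tends to the post-critical set [M94, Theorem 3.9]. Only countably many orbits can do so, because the cycles in $P_J$ are repelling.

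By (4.2) and $\Pi$-invariance, $\sigma_n/\sigma\to0$ uniformly on $\widetilde K$. Choose $N$ and $\theta\in(0,1)$ with $\sigma_N\le\theta^N\sigma$ on $\widetilde K$, and form the usual adapted metric

$$\tau^2=\sum_{k=0}^{N-1}\theta^{-2k}\sigma_k^2.$$

On $\widetilde K$ we have $f_*\tau^2=\theta^2(\tau^2-\sigma^2+\theta^{-2N}\sigma_N^2)\le\theta^2\tau^2$. The last assertion follows from Lemma 4.1. $\square$

## 5. Maps whose Julia set is the sphere

Throughout this section, $f$ is a rational map of compact type that is not a Lattès map. Then $\chi(\mathcal O)<0$, so $\widetilde K=U=\mathbb D$. The Julia set is $\widehat{\mathbb C}$, so every non-empty open set is mapped onto $\widehat{\mathbb C}$ by some iterate.

Push-forward now preserves total area, and the pointwise inequality of Proposition 4.2 is impossible. Its consequence for distances survives at large scales.

**Proposition 5.1.** *There are a metric $\tau$ and constants $\theta<1$ and $C$ with $\Delta_\tau\le\theta\operatorname{dist}_\tau+C$.*

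### 5.1. The invariant metric

We construct the invariant area form in a way that controls its zeros.

**Lemma 5.2.** *There is a metric $\rho$ with $f_*\rho^2=\rho^2$ whose density has the following local form. Writing $\rho^2=w|dz|^2$, for each $z_0\in\mathbb D$ there are $c>0$ and an integer $k(z_0)\ge0$ such that*

$$w(z)=c\,|z-z_0|^{2k(z_0)}(1+o(1))\qquad(z\to z_0). \tag{5.1}$$

*Proof.* Write $w_n=\sum_j|F_{n,j}|^2$ with $F_{n,j}$ holomorphic, and put

$$B_n(z,\zeta)=\sum_jF_{n,j}(z)\overline{F_{n,j}(\zeta)}.$$

These functions are holomorphic in $(z,\bar\zeta)$. By (4.2) and the Cauchy–Schwarz inequality, they are locally bounded, uniformly in $n$. By Montel's theorem, a subsequence of the averages $\frac1n\sum_{j<n}B_j$ converges locally uniformly to a function $B$. Let $w(z)=B(z,z)$.

The form $\rho^2=w|dz|^2$ is $\Pi$-invariant. It gives the sphere the same area as $\sigma^2$ does, so $B\not\equiv0$. Applying $f_*$ changes the $n$-th average by $(\sigma_n^2-\sigma^2)/n$, which tends to zero. Hence $f_*\rho^2=\rho^2$.

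Expand $B(z,\zeta)=\sum a_{jl}(z-z_0)^j\,\overline{(\zeta-z_0)}^{\,l}$. The corresponding coefficient matrices of the $B_n$ are positive semi-definite, so in the limit $a_{jj}\ge0$ and $|a_{jl}|^2\le a_{jj}a_{ll}$. Since $B\not\equiv0$, there is a least $k$ with $a_{kk}>0$. Then $a_{jl}=0$ unless $j,l\ge k$. This gives (5.1), which also shows that the zeros of $w$ are isolated. $\square$

Away from the zeros of $\rho$, define $p_i=g_i^*\rho^2/\rho^2$. Then $p_i\ge0$ and $\sum_ip_i=1$.

**Lemma 5.3.** *The functions $p_i$ extend continuously to $\mathbb D$, and at least one of them has a zero.*

*Proof.* Near a point $z$, the density of $g_i^*\rho^2$ also has the form (5.1), with exponent $k'$ given by

$$k'+1=(k(g_iz)+1)\deg_zg_i .$$

Since $p_i\le1$, we have $k'\ge k(z)$. So $p_i$ has a limit at $z$, and the limit is positive exactly when $k'=k(z)$.

Suppose that no $p_i$ has a zero. Define a function $m$ on the sphere by $m(\varpi z)=\nu(\varpi z)/(k(z)+1)$. It equals $1$ outside a finite set.

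Given $f(y)=x$, choose $z$ and $i$ with $\varpi z=x$ and $\varpi g_iz=y$. Comparing local degrees in $f\circ\varpi\circ g_i=\varpi$ gives

$$\nu(x)=\deg_yf\cdot\nu(y)\cdot\deg_zg_i.$$

Dividing by $k(z)+1=(k(g_iz)+1)\deg_zg_i$, we get

$$m(f(y))=\deg_yf\cdot m(y).$$

Every point has an iterated preimage at which $m=1$, so $m$ takes integer values. Thus $f$ is a self-covering of the compact orbifold $(\widehat{\mathbb C},m)$, which therefore has Euler characteristic zero. Since $\nu_f$ divides $m$, we get $\chi(\mathcal O_f)\ge0$. So $f$ is a Lattès map, a contradiction. $\square$

### 5.2. Rigid segments

By Lemma 4.1, $\Delta_\rho\le\operatorname{dist}_\rho$. A *rigid segment* is an isometric embedding $s\colon[0,1]\to(\mathbb D,\operatorname{dist}_\rho)$ with $\Delta_\rho(s(0),s(1))=1$. Let $S\subset\widehat{\mathbb C}$ be the union of the projections of all rigid segments. By cocompactness and the Arzelà–Ascoli theorem, $S$ is compact. It may be empty.

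**Lemma 5.4.** *Every $p_i$ is positive on $\widetilde S$. In particular, $S\ne\widehat{\mathbb C}$.*

*Proof.* Let $s$ be rigid. For $t\le t'$, let $V(t,t')\in\mathbb R_{\ge0}^d$ have coordinates $\operatorname{dist}_\rho(g_is(t),g_is(t'))$. Its Euclidean norm is at most $t'-t$, and $V(0,1)$ has norm $1$. In each coordinate,

$$V(0,1)\le V(0,t)+V(t,t')+V(t',1).$$

The three norms on the right add up to at most $1$. So this inequality is an equality, each of the three norms takes its largest allowed value, and the three vectors are parallel. Hence

$$\operatorname{dist}_\rho(g_is(t),g_is(t'))=c_i|t-t'|,\qquad\text{where }(c_i)=V(0,1).$$

A non-constant holomorphic map is not constant on an arc, so $c_i>0$.

Suppose $p_i(s(t))=0$. Since $g_i^*\rho=\sqrt{p_i}\,\rho$ and $p_i$ is continuous, the left side above is $o(|t-t'|)$ as $t'\to t$. This contradicts $c_i>0$. The last assertion now follows from Lemma 5.3. $\square$

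We identify functions on $\widehat{\mathbb C}$ with $\Pi$-invariant functions on $\mathbb D$. The transfer operator

$$\mathcal Lu=\sum_ip_i\cdot(u\circ g_i)$$

preserves invariance by (2.1), and continuity by Lemma 5.3.

**Lemma 5.5.** *There is a continuous function $u$ on $\widehat{\mathbb C}$ with $\mathcal Lu<u$ on $S$.*

*Proof.* Let $\beta\ge0$ be a continuous function vanishing exactly on $S$. Choose $N\geq 1$ with $f^N(\widehat{\mathbb C}\setminus S)=\widehat{\mathbb C}$.

Each $x\in S$ has a backward orbit $x=x_0,x_1,\dots,x_j$, with $1\le j\le N$, that first leaves $S$ at $x_j$. By Lemma 5.4, every step of this orbit has positive weight in $\mathcal L$. So $\mathcal L^j\beta(x)>0$.

Put $u=-\sum_{j=0}^{N-1}(N-j)\mathcal L^j\beta$. Then

$$u-\mathcal Lu=\sum_{j=1}^N\mathcal L^j\beta-N\beta,$$

which is positive on $S$. $\square$

### 5.3. Proof of Proposition 5.1

For small $\varepsilon>0$, define a metric by $\tau_\varepsilon^2=(1+\varepsilon u)\rho^2$. Then

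$$f_*\tau_\varepsilon^2=(1+\varepsilon\mathcal Lu)\rho^2=\frac{1+\varepsilon\mathcal Lu}{1+\varepsilon u}\,\tau_\varepsilon^2 . \tag{5.2}$$

We claim that for all sufficiently small $\varepsilon>0$,

$$\operatorname{dist}_{\tau_\varepsilon}(x,y)=1\quad\Longrightarrow\quad\Delta_{\tau_\varepsilon}(x,y)<1. \tag{5.3}$$

Otherwise there are $\varepsilon_j\to0$ and isometric embeddings $s_j$ of $[0,1]$, for the metrics $\tau_j=\tau_{\varepsilon_j}$, with $\Delta_{\tau_j}(s_j(0),s_j(1))\ge1$. After translating by $\Pi$, the points $s_j(0)$ lie in a compact set. The ratio $\operatorname{dist}_{\tau_j}/\operatorname{dist}_\rho$ tends uniformly to $1$. So a subsequence of the $s_j$ converges uniformly, and the limit is a rigid segment.

The limit lies in $\widetilde S$. Hence for some large $j$, the segment $s_j$ lies in the open set $\{\mathcal Lu<u\}$. By (5.2) and compactness of $s_j$, there is $\kappa<1$ with $f_*\tau_j^2\le\kappa^2\tau_j^2$ near $s_j$. Lemma 4.1 gives $\Delta_{\tau_j}(s_j(0),s_j(1))\le\kappa$, a contradiction.

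Fix $\tau=\tau_\varepsilon$ satisfying (5.3). Pairs at distance $1$ form a compact set modulo $\Pi$, so $\Delta_\tau$ has a maximum $\theta<1$ on them. Cutting an arbitrary geodesic into unit pieces and one shorter piece gives $\Delta_\tau\le\theta\operatorname{dist}_\tau+C$. $\square$

## 6. From metrics back to graphs

**Lemma 6.1.** *Let $f$ be rational, $K$ a core, $\tau$ a metric, and $Y=(\widetilde K,\operatorname{dist}_\tau)$. For every $\varepsilon>0$ there is an elastic net $G$ with $E_1(\widetilde G)\le(1+\varepsilon)^2E_1(Y)$.*

*Proof.* Take $o$ over a point of $\operatorname{int}K\setminus P$. Choose $r$ so that every point of $Y$ is within $r$ of the orbit $\Pi o$, and let $R\ge(2r+1)/\varepsilon$.

Finitely many $h\ne1$ satisfy $\|h\|_Y\le R+2r$. For each of them, choose a path from $o$ to $ho$ of length at most $R+2r+1$ whose projection is a spherical polygonal loop in $K\setminus P$. Let $G$ be the union of these loops and a polygonal spine in $K$ through $\varpi(o)$. With vertices at all crossings, $G$ is a finite embedded graph. Give each edge its $\tau$-length.

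Since $\widetilde G\subset Y$, we have $\|h\|_Y\le\|h\|_{\widetilde G}$ for all $h$. In the other direction, cut a geodesic of $Y$ from $o$ to $ho$ into at most $\|h\|_Y/R+1$ pieces of length at most $R$. Move each division point by at most $r$ to a point of $\Pi o$. Consecutive distinct points are then joined by translates of the chosen paths, so

$$\|h\|_{\widetilde G}\le(R+2r+1)(\|h\|_Y/R+1)\le(1+\varepsilon)\|h\|_Y+C .$$

Now apply (2.2). $\square$

We prove Theorem 1 with two further conditions.

**Theorem 1′.** *Conditions (1)–(4) of Theorem 1 are equivalent to each other and to each of the following.*

5. *Some model $Y$ has $E_n(Y)<1$ for some $n\ge1$.*
6. *There is $\theta<1$ such that every model $Y$ satisfies $E_n(Y)\le C_Y\theta^{2n}$ for all $n$.*

*Proof.* By Lemma 2.3, (6) implies (4), and (3) implies (5). Each of (2) and (4) implies (3). By Proposition 3.3, (5) implies (1). It remains to deduce (2) and (6) from (1).

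The energies depend only on the recursion (2.1), so we may take $f$ to be rational. Proposition 4.2 or 5.1 gives a model $Y=(\widetilde K,\operatorname{dist}_\tau)$ with $\Delta_\tau\le\theta\operatorname{dist}_\tau+C$ and $\theta<1$. Let $\Delta_n$ be the pseudo-metric of Lemma 2.2 for $b_v=g_v$ with $|v|=n$. Then

$$\Delta_{n+1}(x,y)=\Bigl(\sum_{|v|=n}\Delta_\tau(g_vx,g_vy)^2\Bigr)^{1/2}\le\theta\,\Delta_n(x,y)+Cd^{n/2}.$$

By induction $\Delta_n\le\theta^n\operatorname{dist}_\tau+C_n$, so

$$E_n(Y)\le\theta^{2n}. \tag{6.1}$$

Condition (6) follows from (2.2). Condition (2) follows from Lemmas 6.1 and 2.3, with $\varepsilon$ chosen so that $(1+\varepsilon)\theta<1$. $\square$

## 7. Embedding energy for orbi-spines

In this section $f$ is of non-compact type.

**Definition 7.1.** An *elastic orbi-spine* is a connected elastic graph $G\subset S^2\setminus P_F$, with $P_J$ among its vertices, such that each complementary component contains exactly one point of $P_F$. The graph $G_n=f^{-n}(G)$ inherits lengths from $G$. We define $\operatorname{Emb}[\phi_G^n]$ to be the infimum of (1.1) over all $\Pi$-equivariant PL maps $\psi\colon\widetilde G_n\to\widetilde G$.

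The radial deformation retraction of $S^2\setminus P_F$ onto $G$ lifts to $U$. So $\widetilde G$ is a tree, and it is a model. When $P_J=\emptyset$, orbi-spines are spines, and the equivariant maps are the lifts of the maps homotopic to $\phi_G^n$. The definition then agrees with that of [T20].

The sum in (1.1) descends to a step function $F_\psi$ on $G$. The group $\Pi$ acts freely on open edges, so change of variables gives

$$\int_G\lambda^2F_\psi=\int_{G_n}(\lambda\circ\psi)^2\,|\psi'|^2 \tag{7.1}$$

for every step function $\lambda$ on $G$.

We first show that a certificate for embedding energy gives one for path energy, on the same graph and with the same $n$.

**Proposition 7.2.** *If $\operatorname{Emb}[\phi_G^n]<t^2$ with $t>0$, then $E_n(\widetilde G)\le t^2$ for some new choice of edge lengths on $G$.*

*Proof.* Choose $\psi$ with $\operatorname{Emb}(\psi)<t^2$. For non-negative edge lengths $x$ on $G$, put

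$$\|x\|^2=\sum_e\frac{x(e)^2}{\alpha(e)},\qquad\Phi(x)(e)=\Bigl(\sum_{f^n(e')=e}\operatorname{length}_x(\psi|_{e'})^2\Bigr)^{1/2}.$$

The map $\Phi$ is continuous, homogeneous and subadditive. Apply the Cauchy–Schwarz inequality on each edge $e'$, and then (7.1) with $\lambda=x/\alpha$. This gives $\|\Phi(x)\|^2\le\operatorname{Emb}(\psi)\|x\|^2$.

Hence $x=\sum_{k\ge0}t^{-k}\Phi^k(\alpha)$ converges, is positive, and satisfies $\Phi(x)\le tx$. Give $G$ the lengths $x$, and take $b_v=\psi\circ g_v$ in Lemma 2.2. Then $\Delta\le t\operatorname{dist}$ on adjacent vertices of $\widetilde G$, and therefore on all pairs of vertices. $\square$

**Lemma 7.3.** *Every equivariant PL map $\psi\colon\widetilde G_n\to\widetilde G$ satisfies*

$$\operatorname{Emb}[\phi^n_G]\le\frac1{\min_e\alpha(e)}\int_{G_n}|\psi'|^2 .$$

*Proof.* Let $\varepsilon>0$. Reparametrize each edge $e$ of $G$ by the PL homeomorphism $\xi$ with

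$$\xi'=\frac{c_e}{F_\psi+\varepsilon},\qquad c_e=\alpha(e)\Big/\int_e(F_\psi+\varepsilon)^{-1}.$$

Lift $\xi$ to $\widetilde G$, fixing the vertices. On $e$ we have $F_{\xi\circ\psi}\circ\xi=\xi'F_\psi\le c_e$. The harmonic mean is at most the arithmetic mean, so $c_e\le\varepsilon+\alpha(e)^{-1}\int_eF_\psi$. Use (7.1) with $\lambda=1$, and let $\varepsilon\to0$. $\square$

*Proof of Theorem 2.* Clearly (3) implies (2). By Propositions 7.2 and 3.3, (2) implies (1).

Assume (1). Isotopies relative to $P$ lift by $f^n$ and do not change $\operatorname{Emb}[\phi_G^n]$. So we may take $f$ rational and $G$ piecewise geodesic for $\sigma$. Choose a core $K\supset G$, so that $G_n\subset K$ for all $n$. Let $\tau$ and $\theta$ be as in Proposition 4.2.

There is an equivariant Lipschitz map $r\colon(\widetilde K,\operatorname{dist}_\tau)\to\widetilde G$. To construct it, take an invariant smooth triangulation of $\widetilde K$ with the points over $P_J$ among its vertices. Send each vertex, equivariantly, to a point of the tree fixed by its stabilizer. Then extend over the finitely many orbits of edges and triangles by coning along geodesics.

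Let $\psi_n\colon\widetilde G_n\to\widetilde G$ agree with $r$ on vertices and map each edge to a geodesic at constant speed. Iterating (4.1), we get

$$\int_{G_n}|\psi_n'|^2\le C\sum_{e'\subset G_n}\operatorname{length}_\tau(e')^2\le C\theta^{2n}\sum_{e\subset G}\operatorname{length}_\tau(e)^2,$$

where $C=\operatorname{Lip}(r)^2/\min_e\alpha(e)$. By Lemma 7.3, $\operatorname{Emb}[\phi_G^n]\to0$, which gives (3). $\square$

## 8. Asymptotics of other energies

The iterated monodromy group $\operatorname{IMG}(f)$ is the quotient of $\Pi$ by the kernel of its action on words. It inherits the recursion $h\mapsto h_v$. With $\|\cdot\|$ a word length, its contraction coefficients [MNZ, N26a] are

$$\eta_p=\lim_{n\to\infty}\Biggl(\limsup_{\|h\|\to\infty}\frac{\bigl(\sum_{|v|=n}\|h_v\|^p\bigr)^{1/p}}{\|h\|}\Biggr)^{1/n}.$$

The *critical exponent* $p_c=\inf\{p:\eta_p<1\}$ is at most the Ahlfors-regular conformal dimension of the Julia set [MNZ, §4].

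**Corollary 8.1.** *Let $f$ be a post-critically finite rational map whose Julia set is the sphere, and suppose that $f$ is not a Lattès map. Then $p_c(\operatorname{IMG}(f))<2$. In particular, the critical exponent is strictly less than the conformal dimension.*

*Proof.* Apply Theorem 1′ to a Cayley graph of $\Pi$. There are $n$ and $C$ such that

$$\Bigl(\sum_{|v|=n}\|h_v\|^2\Bigr)^{1/2}\le\tfrac12\|h\|+C\quad\text{for all }h\in\Pi.$$

The same inequality holds in $\operatorname{IMG}(f)$, as we see by choosing a shortest preimage of each element.

For $p<2$, the $\ell^p$ norm on $\mathbb R^{d^n}$ is at most $d^{n(1/p-1/2)}$ times the $\ell^2$ norm. So for $p$ slightly less than $2$, the inequality holds for the $\ell^p$ norm with $\frac34$ in place of $\frac12$ and a larger $C$. Iterating it gives $\eta_p\le(3/4)^{1/n}<1$. Finally, the conformal dimension is at least the topological dimension, which is $2$. $\square$

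Nekrashevych [N26a] proves that $\eta_p$ is at most the asymptotic $p$-modulus $\theta_p$, and asks for which groups the two are equal. He also shows that $\theta_p\ge1$ for $p$ below the conformal dimension. Hence equality fails, for $p$ slightly less than $2$, for every map in Corollary 8.1.

We also get a gap in W. Thurston's inequality that is uniform over curves and iterates.

**Corollary 8.2.** *Let $f$ be a post-critically finite rational map that is not a Lattès map. There is $\theta<1$ such that, for every $n$ and every multi-curve, the Thurston matrix for $f^n$ has spectral radius at most $\theta^{2n}$.*

*Proof.* Take the model $Y$ in (6.1). By Lemma 3.2, the matrix sends the positive vector $x=(\ell_Y(\gamma_i)^2)_i$ to a vector that is at most $\theta^{2n}x$ in each coordinate. $\square$
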